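# Core Decompositions for Homogeneous Varieties: A Uniform Degree Bound for All Their Secant Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Secant varieties of rational homogeneous varieties describe low border rank for tensors of every symmetry type. We prove that for each $r$ there is a number $d(r)$ such that the $r$-th secant variety of every complex rational homogeneous variety, in every homogeneous embedding, is the zero set of polynomials of degree at most $d(r)$. The bound depends on neither the group nor the representation. For $r=1$ this is a theorem of Kostant. For general $r$, bounds were known only within particular families, such as Segre varieties, Grassmannians and spinor varieties. The proof has a parallel in mode-wise CUR decompositions: a vector of small border rank is a bounded core multiplied by factors with coefficients in a small commutative algebra, and restrictions that retain this algebra can be undone.

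**Keywords:** border rank, secant variety, CUR decomposition, flag variety, pure spinor

## 1 Introduction

A matrix has rank at most $r$ exactly when its minors of size $r+1$ vanish, whatever its dimensions. Arrays of higher order come in many symmetry types: general, symmetric, partially symmetric, alternating, harmonic, and so on. Each type is an irreducible representation $V$ of a semisimple group $G$, and its elements of rank one form the cone $X$ of highest weight vectors. The limits of sums of $r$ points of $X$ form the secant variety $\sigma_r(X)$. Equations of $\sigma_r(X)$ are what certify lower bounds on border rank.

Kostant showed that $X$ is always defined by quadrics (see [15]). One would like a statement of the same generality for $\sigma_r(X)$. Draisma and Kuttler [9] bounded the degree in terms of $r$ for ordinary tensors, and other families have since been treated one at a time. These proofs pass to a limit of the family and show that it is Noetherian up to symmetry. It is not clear what limit would serve for all flag varieties, let alone for all pairs $(G,V)$.

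We instead rebuild a vector from a small core, in the spirit of the mode-wise CUR decompositions of Cai, Hamm, Huang and Needell [3]. There a tensor is rebuilt from a core subtensor by multiplying along each mode, and the reconstruction is exact when the core retains the multilinear rank. In our setting the role of the rank is played by a finite-dimensional commutative algebra $A$, and the mode-wise factors have coefficients in $A$. Such factors can be lifted to any border rank decomposition of a restriction. This recovers the border rank of the vector along with the vector itself.

### 1.1 Contributions

1. We give a core decomposition for limits of sums of $r$ pure spinors, with a core of dimension at most $4r^5$ (Theorem 3.1).
2. We prove that $\sigma_r(X)$ is defined set-theoretically in a degree depending only on $r$, for all $G$ and $V$ (Theorem 3.2).
3. We deduce a single linear-algebraic test for border rank at most $r$. For fixed $r$, its cost is polynomial in $\dim V$.

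### 1.2 Organization

Section 2 fixes notation and Section 3 states the results. Section 4 proves the core decomposition. Section 5 shows that its algebra is intrinsic, and Section 6 proves the degree bound. Section 7 lists remaining questions.

### 1.3 Prior Art

Set-theoretic bounds depending only on $r$ are due to Draisma and Kuttler for Segre varieties [9] and to Draisma and Eggermont for Grassmannians in the Plücker embedding [8]. Chiu, Draisma, Eggermont, Seynnaeve and Tairi treated spinor varieties [6].

Sam bounded the degrees of ideal generators and syzygies for Veronese varieties [19, 20]. His results extend to partial flag varieties, with a bound depending on the dimensions of the subspaces in the flag. Laudone [14] treated ideals for Plücker embeddings and asked about Segre–Veronese embeddings. For $r=2$ there are explicit equations in several families [13, 17, 18], although cubics do not always suffice [16]. Secant varieties of flag varieties are studied through apolarity in [2].

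To our knowledge, no bound depending only on $r$ was known for flag varieties of arbitrary type, even for complete flags. Theorem 3.2 contains the set-theoretic secant bounds of [6, 8, 9] and does not use them.

Several of our tools have precedents.

- Reconstruction from fibers along all modes goes back to [4], and reconstruction from a nonzero minor is central to [8, 9].
- Multiplier rings of lattices are classical [7]. Our use of them is close in spirit to the unrestrictions of Jagiełła and Jelisiejew [12].
- The independence of forms of high rank, and its expression through ultraproducts, come from [1, 10].
- Lemma 6.2 is a variant of inheritance [13].

## 2 Preliminaries and Notation

We work over $\mathbb C$ and put $\mathcal O=\math{}\mathbb C[[t]]$ and $K=\mathbb C((t))$. "Integral" means having coefficients in $\mathcal O$.

| Notation | Meaning |
|---|---|
| $X$ | cone of highest weight vectors in $V=V_\lambda$ |
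| $\sigma_r(X)$ | closure of the set of sums of $r$ points of $X$ |
| $Z_d(X)$ | zero set of the equations of $\sigma_r(X)$ of degree at most $d$ |
| $\Lambda L$ | exterior algebra of $L$ |
| $\iota_\alpha$ | contraction with $\alpha\in L^*$ |

### 2.1 Homogeneous Varieties

Let $G$ be simply connected and semisimple. Write $\lambda$ as a sum of $n$ fundamental weights, repetitions allowed. Then $V$ is the submodule of a product $V_1\otimes\cdots\otimes V_n$ of fundamental representations generated by the highest weight vector $v=v_1\otimes\cdots\otimes v_n$. We call the indices $i\in[n]$ *modes*. Each mode sits on a node of the Dynkin diagram. For $I\subseteq[n]$, let $X_I$ be the cone associated with the modes in $I$.

The set $Z_d(X)$ is a closed $G$-stable cone. For $d\ge1$, it does not change if $V$ is placed in a larger space. A linear map that sends $X$ into another such cone $X'$ sends $Z_d(X)$ into $Z_d(X')$.

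By curve selection, $T\in\sigma_r(X)$ if and only if $T$ has a *border decomposition*
$$z_1+\cdots+z_r=T+O(t),\qquad z_j\in X(K).$$
Perturbing the terms by high powers of $t$, we may place them in any given dense open subset of $X$. Rescaling some terms and discarding others, we may also make them linearly independent over $K$.

### 2.2 Spinors

We use standard facts from [5]. The quadratic space $W=L\oplus L^*$ acts on $\Lambda L$ by exterior multiplication and contraction. *Pure spinors* are the multiples of points in the orbit $\mathrm{Spin}(W)\cdot1$. Those with constant term $1$ are the exponentials $e^\eta$ with $\eta\in\Lambda^2L$, and
$$(\ell+\alpha)\,e^\eta=(\ell+\iota_\alpha\eta)\wedge e^\eta\qquad(\ell\in L,\ \alpha\in L^*).\tag{1}$$
This description is valid over any commutative $\mathbb C$-algebra: if $\gamma\in\mathrm{Spin}(W)$ and $\gamma e^\eta$ has invertible constant term, then it is a unit times an exponential.

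The *support* of $R\in\Lambda L$ is the smallest subspace $L_0$ with $R\in\Lambda L_0$. The dimension of the support of a two-form is its rank.

### 2.3 Tensor CUR Decompositions

Let $\mathcal R$ be a subtensor of $\mathcal A$. Let $C_i$ collect the mode-$i$ fibers through $\mathcal R$, and let $U_i$ be the mode-$i$ unfolding of $\mathcal R$. By [3, Theorem 3.1],
$$\mathcal A=\mathcal R\times_1(C_1U_1^\dagger)\cdots\times_n(C_nU_n^\dagger)$$
holds if and only if $\mathcal R$ and $\mathcal A$ have the same multilinear rank. Pure spinors may have large unfolding ranks, so we need an analogue of this statement to address the following problem.

**Question 1.** Is there a number $d$, depending only on $r$, such that $Z_d(X)=\sigma_r(X)$ for all $G$ and $\lambda$?

## 3 Main Results

### 3.1 Core Decomposition

**Theorem 3.1.** *Let $y_j=c_je^{\omega_j}$, $1\le j\le r$, be linearly independent over $K$, with $c_j\in K$ and $\omega_j$ integral. Regard $y=(y_j)$ as an element of $\Lambda L\otimes K^r$. Let $N\subset K^r$ be the $\mathcal O$-span of its coordinates, and let $S=\{s\in K^r:sN\subseteq N\}$. Then*
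$$y=R\wedge e^\eta,\qquad \eta\in\Lambda^2L\otimes S,\quad R\in\Lambda L_0\otimes N,$$
*where $L_0$ is a direct summand of $L\otimes\mathcal O$ of rank at most $4r^5$.*

Any finite family of nonzero pure spinors over $K$ has integral $\omega_j$ after a general translation by $\mathrm{Spin}(W)$. The element $R$ is the core, and $e^\eta$ takes the place of the factors $C_iU_i^\dagger$.

### 3.2 Characterization of Border Rank

Regard $V_{m\lambda}$ as the span in $\mathrm{Sym}^mV$ of the powers $x^m$ with $x\in X$.

**Theorem 3.2.** *For every $r\geq1$ there is $d=d(r)$ with the following property. For every complex semisimple group $G$, every dominant integral weight $\lambda$ and every $T\in V_\lambda$, the following are equivalent:*

1. *$T\in\sigma_r(X)$;*
2. *$T\in Z_d(X)$;*
3. *$T^d$ lies in $\sum_{d_1+\cdots+d_r=d}V_{d_1\lambda}\cdots V_{d_r\lambda}\subseteq\mathrm{Sym}^dV$.*

The space in (3) is spanned by the $d$-th powers of points of $\sigma_r(X)$. Its annihilator is the degree-$d$ part of the ideal, so (2) and (3) are equivalent. The content of the theorem is that (2) implies (1).

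**Corollary 3.3.** *One degree $d(r)$ suffices to define set-theoretically the $r$-th secant varieties of all Segre–Veronese varieties, all flag varieties, all orthogonal and symplectic Grassmannians, and all their products, embedded by any complete very ample linear system.*

**Example 3.4.** We will embed every $X$ in a cone $Y$ of pure spinors. This alone does not prove the theorem, because $\sigma_r(Y)\cap V$ can be larger than $\sigma_r(X)$. For the orthogonal group acting on $\Lambda^kE$ with $k$ small, every decomposable vector lies in $Y$, but only the isotropic ones lie in $X$.

### 3.3 Computational Complexity

Suppose that $v$ and the matrices of the Chevalley generators on $V$ are given. Then $V_{m\lambda}$ is obtained by closing the line through $v^m$ under these operators. Condition (3) can therefore be tested with $(\dim V)^{O_r(1)}$ arithmetic operations.

## 4 Proof of the Core Decomposition

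In the setting of Theorem 3.1, let $M$ be the lattice of integral vectors of the form $\sum a_jy_j$ with $a_j\in K$. It is dual to $N$ under the pairing $\sum a_jb_j$. Hence $s\in S$ exactly when the map $y_j\mapsto s_jy_j$ preserves $M$. The reduction $\bar M\subseteq\Lambda L$ modulo $t$ has dimension $r$.

**Lemma 4.1.** *Every nonzero $w\in\bar M$ has a nonzero component of degree at most $2r-2$.*

*Proof.* Suppose its lowest degree is $q\ge2r-1$. Choose a monomial of that degree in $w$, and set all other basis vectors of $L$ to zero. We may thus assume that $\dim L=q$ and that $w$ is a top form.

Choose integral covectors $\alpha_1,\dots,\alpha_r$, independent modulo $t$, such that $(\omega_i-\omega_j)(\alpha_i,\alpha_j)=0$ for $i<j$. This is possible because the solutions for $\alpha_j$ form a direct summand of rank at least $q-j+1\ge j$.

The operators $a_j=\alpha_j-\iota_{\alpha_j}\omega_j$ anticommute, and $a_jy_j=0$ by (1). So the reduction of $a_1\cdots a_r$ kills $w$. But the component of degree $q-r$ of this product applied to $w$ is the contraction of a top form with $r$ independent covectors, which is nonzero. ∎

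**Lemma 4.2.** *The kernel of the multiplication map $L\otimes\bar M\to\Lambda L$ has dimension at most $2r^3$.*

*Proof.* Order monomials by degree and then lexicographically. Choose a basis $w_1,\dots,w_r$ of $\bar M$ with distinct least monomials. By Lemma 4.1, these involve at most $2r^2$ basis vectors of $L$. As $\ell$ runs over the remaining basis vectors, the products $\ell\wedge w_b$ have distinct least monomials. They are therefore independent. ∎

*Proof of Theorem 3.1.* Put the map $L\otimes M\to\Lambda L\otimes\mathcal O$ in Smith normal form. By Lemma 4.2, at most $2r^3$ basis vectors of the source fail to map to basis vectors of the target. They lie in $L'\otimes M$ for some direct summand $L'\subseteq L\otimes\mathcal O$ of rank at most $2r^4$. Consequently, every element of $L\otimes M_K$ with integral image lies in
$$L\otimes M+L'\otimes M_K.\tag{2}$$

Let $\alpha,\beta$ be integral covectors vanishing on $L'$, and let $w=\sum a_jy_j\in M$. The element $\sum\iota_\alpha\omega_j\otimes a_jy_j$ has the integral image $\iota_\alpha w$, so it lies in (2). Applying $\beta$ gives $\sum\omega_j(\alpha,\beta)a_jy_j\in M$. Thus $(\omega_j(\alpha,\beta))_j\in S$.

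After choosing a complement to $L'$, we can therefore write $\omega_j=\eta_j+\zeta_j$, where $\eta$ has coefficients in $S$ and $\zeta_j\in L'\wedge L$. Each $\zeta_j$ has rank at most $4r^4$. Let $L_0$ be the direct summand spanned over $K$ by their supports. Then $R=y\wedge e^{-\eta}$ has coordinates in $N$, and its components $c_je^{\zeta_j}$ are supported on $L_0$. ∎

## 5 Uniqueness of the Decomposition

From now on we work in an ultraproduct over a nonprincipal ultrafilter. Spaces, groups and vectors are sequences of such objects, and operations are performed termwise. We keep the symbols $\mathbb C,\mathcal O,K$ for the ultrapowers. A nonnegative integer is *finite* if it is bounded along the ultrafilter, and *infinite* otherwise. By Łoś's theorem, Theorem 3.1 and the usual facts of algebra remain available. A finite-dimensional algebra over the ultrapower is itself an ultraproduct of algebras.

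Let $Q$ be the quotient of $\Lambda^2L$ by the forms of finite rank. Let $\mathcal P=\mathrm{Sym}(Q^*)$ be the ordinary symmetric algebra on its full dual. These two objects are not formed termwise.

Let $B$ be a finite-dimensional commutative algebra. A form $\eta\in\Lambda^2L\otimes B$ defines a homomorphism $\mathcal P\to B$, written $s\mapsto s(\eta)$. We write $\eta\equiv\eta'$ if the coefficients of $\eta-\eta'$ in a basis of $B$ have finite rank. This holds exactly when the two homomorphisms agree. Every $\eta$ is congruent to a form with coefficients in the image of $\mathcal P$.

**Definition 1.** A *core presentation* of $T\in\Lambda L$ is an expression
$$T=c(R\wedge e^\eta),$$
where $\eta\in\Lambda^2L\otimes B$, $N$ is a finite-dimensional $B$-module, $c\in N^*$, and $R\in\Lambda L\otimes N$ has finite-dimensional support.

One may replace $\eta$ by a congruent form and absorb the difference into $R$. Sums of presentations are presentations over product algebras. If $\sum y_j=T+O(t)$ in Theorem 3.1, reduction modulo $t$ gives a core presentation of $T$, with $c$ induced by summation.

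### 5.1 The Fiber Algebra

**Lemma 5.1.** *If all components of finite degree of $c(R\wedge e^\eta)$ vanish, then $c(s(\eta)R\wedge e^\eta)=0$ for every $s\in\mathcal P$.*

*Proof.* We may assume $\eta=\sum_{a=1}^m\omega_a\otimes b_a$, with the $\omega_a$ independent in $Q$. Let $L_0$ be the support of $R$. We claim that the monomials of finite degree in the $\omega_a$ are linearly independent over $\Lambda L_0$.

Let $F$ be a nonzero polynomial of degree $k$ with coefficients in $\Lambda L_0$. Choose covectors restricting to a basis of $L_0^*$. Then choose $km$ pairs $(\alpha_l,\beta_l)$ of covectors in succession. Each pair should vanish on $L_0$ and be orthogonal, under every $\omega_a$, to all covectors chosen before it. The $\omega_a$ remain independent on subspaces of finite codimension. We can therefore arrange that the vectors $u_l=(\omega_a(\alpha_l,\beta_l))_a$ form $k$ bases of $\mathbb C^m$.

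Restriction to these covectors sends $\omega_a$ to $\omega_a^0+\sum_lu_{l,a}\epsilon_l$. Here $\omega_a^0\in\Lambda^2L_0$, and the $\epsilon_l$ are independent commuting variables of square zero. The coefficient of $\epsilon_{l_1}\cdots\epsilon_{l_k}$ in $F(\omega)$ is the polarization of the top part of $F$ at $u_{l_1},\dots,u_{l_k}$. It is nonzero for some choice of one vector from each basis. This proves the claim.

Expanding the exponential now shows that $c(bR)=0$ for all $b$ in the algebra generated by the $b_a$. That algebra contains all coefficients of $s(\eta)e^\eta$. ∎

By the lemma, the rule $s\cdot T=c(s(\eta)R\wedge e^\eta)$ does not depend on the presentation. By (1), this action of $\mathcal P$ commutes with $W$. We define the *fiber algebra* of $T$ as
$$A=\mathcal P/\mathrm{Ann}(T).$$
It is finite-dimensional. Define $\widetilde T\in\Lambda L\otimes A^*$ by $\widetilde T(a)=a\cdot T$. No nonzero element of $A$ kills $\widetilde T$.

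**Lemma 5.2.** *We have*
$$\widetilde T=R\wedge e^\omega,\qquad T=\widetilde T(1),\tag{3}$$
*where $R$ has finite-dimensional support and $\omega\in\Lambda^2L\otimes A$ induces the quotient map $\mathcal P\to A$.*

*Let $\pi$ be a projection of $L$ whose kernel is finite-dimensional and meets the support of $R$ trivially. Extend it to $\Lambda L$. Then $\pi T$ has the same fiber algebra, and $\widetilde{\pi T}=\pi\widetilde T$.*

*Proof.* Take a presentation $c(R'\wedge e^\eta)$ in which $\mathcal P\to B$ is onto. The map $b\mapsto b\cdot T$ equals $R\wedge e^\eta\in\Lambda L\otimes B^*$, where $R(b)=c(bR')$. It lies in the submodule $\Lambda L\otimes A^*$, and hence so does $R$. Take $\omega$ to be the image of $\eta$.

Since $\pi\omega\equiv\omega$, we have $a\cdot\pi T=\pi(a\cdot T)$. If this vanishes, then $a\,\pi R=0$. Hence $aR=0$, and so $a=0$. ∎

The second assertion is our counterpart of the condition that a CUR core retain the rank.

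### 5.2 Comparison with Border Decompositions

**Lemma 5.3.** *Let $B$ be a local algebra, finite over $\mathbb C$ or $\mathcal O$. Let $x=\gamma(R\wedge e^\eta)$, where $\gamma\in\mathrm{Spin}(W)$, $\eta$ has coefficients in $B$, and $R$ has coefficients in a finite $B$-module and support of finite rank. Let $p$ be the reduction of $\gamma e^\eta$ modulo the maximal ideal.*

1. *If $p$ has a nonzero component of finite degree, then $x=R'\wedge e^{\eta'}$ with $R',\eta'$ of the same kind.*
2. *Otherwise, if $B$ is finite over $\mathbb C$, all components of $x$ of finite degree vanish.*

*Proof.* (1) Let $\ell_1\wedge\cdots\wedge\ell_m$ be a monomial of lowest degree in $p$, and let $\alpha_i$ be the dual basis vectors. Put $u=\prod(\ell_i+\alpha_i)$, a multiple of an element of $\mathrm{Spin}(W)$. Then $up$ has nonzero constant term, so $u\gamma e^\eta$ is a unit times some $e^{\eta'}$. Up to this unit, $x=(\gamma R\gamma^{-1})u^{-1}e^{\eta'}$. The Clifford element on the right involves finitely many vectors, and equation (1) eliminates its contractions.

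(2) Let $\eta_0$ be the reduction of $\eta$. The coefficients of $\eta-\eta_0$ lie in a nilpotent ideal, so $R\wedge e^{\eta-\eta_0}$ has finite degree. Hence $x$ is obtained from $p$ by a Clifford element of finite degree. ∎

The next result shows that every border decomposition carries the fiber algebra.

**Proposition 5.4.** *Let $T\ne0$ satisfy (3). Let $z_j=c_je^{\omega_j}$, $1\le j\le r$, be a border decomposition of $T$, with $\omega_j\in\Lambda^2L\otimes K$. Rescale and discard terms as necessary, and let $r$ denote the number remaining. Then there are an $\mathcal O$-subalgebra $S\subseteq\mathcal O^r$ of rank $r$, a surjection $\varepsilon:S\to A$ extending $\mathcal O\to\mathbb C$, and $\eta\in\Lambda^2L\otimes S$ such that:*

- *(a) $\sum s_jz_j=\varepsilon(s)\cdot T+O(t)$ for all $s\in S$;*
- *(b) $\varepsilon(\eta)\equiv\omega$;*
- *(c) each $\omega_j-\eta_j$ has finite rank over $K$.*

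*Proof.* Make the terms independent. Theorem 3.1 gives $z=\gamma(R'\wedge e^{\eta'})$ for general $\gamma$, with a lattice $N$ and its multiplier ring $S'$. Since $S'$ is finite over $\mathcal O$, it is a product of local rings. This splits $N$ and partitions the terms into groups, each with an integral sum.

Apply Lemma 5.3 to each group. Groups in case 1 contribute vectors with core presentations. The total contribution of the other groups is $T$ minus these, so it also has a core presentation. By case 2, applied modulo $t$, it has no component of finite degree. It vanishes by Lemma 5.1, and we discard those groups.

Now $z=R''\wedge e^\eta$ over the remaining factors of $S'$, with $R''$ supported in finite rank. This gives (c). Let $S$ be the preimage of the image of $\mathcal P\to S'/tS'$. After a change of finite rank, $\eta$ has coefficients in $S$. The kernel of $\mathcal P\to S'/tS'$ kills $T$, which defines $\varepsilon$. Statements (a) and (b) follow from the definition of the action. ∎

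## 6 Proof of the Characterization Theorem

### 6.1 Ingredients for the Proof of Theorem 3.2

We run the argument twice: first for the family of half-spin representations, and then for all pairs $(G,\lambda)$.

Suppose no degree works for the family under consideration. For each $d$, choose a pair in the family with $Z_d(X)\ne\sigma_r(X)$ and with $\operatorname{rank}G+n$ minimal. Choose $T\in Z_d(X)\setminus\sigma_r(X)$ and pass to the ultraproduct. Then $d$ is infinite. So is $\operatorname{rank}G+n$, by Hilbert's basis theorem. Every smaller pair in the family satisfies $Z_d=\sigma_r$.

By minimality, each simple factor of $G$ carries a mode. If $n$ is finite, some factor therefore has infinite rank. We fix one such *distinguished factor*, which is $\mathrm{SL}(E)$, $\mathrm{Sp}(E)$ or $\mathrm{Spin}(E)$.

**Embedding in spinors.** Embed each mode in a spinor module as follows.

- An *exterior mode* $V_i\subseteq\Lambda^kE$ of the distinguished factor goes into $\Lambda E$, the spinor module of $E\oplus E^*$.
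- A *spin mode* of that factor goes into the spinor module of $E$ or $E\oplus\mathbb C$, whichever has even dimension.
- Every other mode goes into $\Lambda V_i$ as the part of degree one.

The tensor product is the spinor module of the orthogonal sum $W$ of these quadratic spaces. The group $G$ acts through $\mathrm{Spin}(W)$, and $v$ is pure.

Take the standard Hermitian product invariant under a compact form of $G$. Both $G$ and $W$ are closed under adjoints. Let $L^*$ be the annihilator of $v$ in $W$, and let $L$ be its adjoint. Then $X\subseteq\Lambda L$ consists of pure spinors, $v=1$, and the constant term is $\langle\,\cdot\,,v\rangle$. In a mode embedded in an exterior algebra, $L$ is spanned by multiplications by the basis vectors absent from $v_i$ and contractions with those present.

**The vector $T$ has a border decomposition into finitely many pure spinors.** In the half-spin run, write $T=T_0+\ell\wedge T_1$ with $T_0,T_1$ free of a basis vector $\ell$. Both maps $T\mapsto T_i$ send $X$ into the cone of a smaller half-spin representation. By minimality each $T_i$ has border rank at most $r$, so $2r$ terms suffice for $T$. In the general run, the half-spin case of the theorem shows that $r$ terms suffice.

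**Lemma 6.1.** *Some $G$-translate of $T$ has a core presentation.*

*Proof.* By Theorem 3.1, $T'=\gamma^{-1}T$ has one for some $\gamma\in\mathrm{Spin}(W)$. Write $\widetilde{T'}=R\wedge e^\omega$ over $A=\prod A_\nu$, with each $A_\nu$ local. Let $\omega_\nu$ be the residue of $\omega$ at $\nu$. Since $\mathcal P\to A$ is onto, $\omega_\nu-\omega_\mu$ has infinite rank for $\nu\ne\mu$.

Fix $\nu$, and let $\mu\ne\nu$. Choose $\alpha$ vanishing on the support of $R$, with $\iota_\alpha(\omega_\nu-\omega_\mu)$ outside that support. The operator $\alpha-\iota_\alpha\omega_\mu$ replaces $R$ by $\iota_\alpha(\omega-\omega_\mu)\wedge R$. The $\nu$-component stays nonzero, because a suitable contraction recovers a unit multiple of the old one. The $\mu$-component is multiplied by coefficients in the maximal ideal.

Repeating this finitely often, we find a product $u$ of vectors of $W$ such that $x=uT$ is nonzero and $\gamma^{-1}x$ has a presentation over $A_\nu$ alone, with the same form $\omega$.

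We have $\langle u^\dagger x,T\rangle>0$, and $Gv$ spans $V$. So $gu^\dagger x$ has nonzero constant term for some $g\in G$. Hence $gx$ has a nonzero component of finite degree. By Lemma 5.3(2), so does $g\gamma e^{\omega_\nu}$.

Nonvanishing of that component is an open condition on $g$, so a single $g$ works for all $\nu$. Lemma 5.3(1) now gives a core presentation of $gT$. ∎

We replace $T$ by this translate and fix $A,R,\omega$ as in (3). In each of the two cases below we show that $T\in\sigma_r(X)$, which is a contradiction.

### 6.2 Infinitely Many Modes

Here $L=\bigoplus L_l$ with $L_l=\mathbb Ch_l\oplus V_l'$, where $V_l'$ is the complement of $v_l$. The space $V_l$ is identified with $\mathbb C\oplus h_l\wedge V_l'$. Let
$$U_I=\Big\{(x_l)_{l\in I}:\ \prod_{l\in I}(1+h_l\wedge x_l)\in X_I\Big\}.$$
This is the big cell of a flag variety, and it is closed in $\bigoplus_{l\in I}V_l'$. We use two standard properties.

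**Lifting.** For $J\subseteq I$, the map $U_I\to U_J$ is a trivial bundle whose fiber is an affine space. So if a ring $S$ surjects onto $A$, an $A$-point of $U_I$ and a compatible $S$-point of $U_J$ come from one $S$-point of $U_I$.

**Gluing.** Let $I,J$ be disjoint. Say that $J$ *separates* $I$ if every path in the Dynkin diagram from a mode in $I$ to a mode outside $I\cup J$ meets the node of a mode in $J$, endpoints included. In that case, points of $U_{[n]\setminus I}$ and $U_{I\cup J}$ that agree on $J$ form a point of $U_{[n]}$. Indeed, fixing the modes in $J$ leaves a flag variety of a Levi subgroup, which is a product over the components of the remaining diagram.

**Step 1: contracting one mode.** Let $\pi_I$ set the $L_l$ with $l\in I$ to zero. It maps $X$ into $X_{[n]\setminus I}$.

Let $i$ be such that $L_i$ meets the support of $R$ trivially. This excludes only finitely many $i$. The mode-$i$ unfolding of $T$ has rank at most $r$, since its minors of size $r+1$ are equations of $\sigma_r(X)$. Hence $T$ and $\widetilde T$ involve only a finite-dimensional part of $L_i$. Applying Lemma 5.2 to that part shows that $\pi_iT$ has fiber algebra $A$, with $\widetilde{\pi_iT}=\pi_i\widetilde T$.

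By minimality, $\pi_iT$ has a border decomposition in $X_{[n]\setminus\{i\}}$ with at most $r$ terms
$$z_j=c_j\exp\Big(\sum_{l\ne i}h_l\wedge x_{l,j}\Big).$$
Take $S,\varepsilon,\eta$ from Proposition 5.4, and put $x_l=(x_{l,j})_j$.

All but finitely many $x_l$ have coefficients in $S$. To see this, let $\phi:K^r\to K$ be a coordinate functional for a basis of $S$. By (c), the matrix $\phi(\sum h_l\wedge x_l-\eta)$ has finite rank. If $\phi(x_l)$ has a pole for $m$ values of $l$, this matrix has an $m\times m$ submatrix with poles on the diagonal and nowhere else. Such a submatrix is nonsingular, so $m$ is finite.

Together with (b), this gives a finite set $C\ni i$ such that
$$\omega\equiv\sum_{l\notin C}h_l\wedge\varepsilon(x_l),\qquad (x_l)_{l\notin C}\in U_{[n]\setminus C}(S).\tag{4}$$

**Step 2: the mode-wise form of $T$.** Apply Step 1 once and put $p_l=\varepsilon(x_l)$. We may take $\omega=\sum_{l\notin C}h_l\wedge p_l$ in (3).

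Changing the sign of one $L_l$ fixes $T$ and $\omega$. It therefore fixes $\widetilde T$ and $R$. So the support of $R$ is the sum of its intersections with the $L_l$, and it involves finitely many modes. After enlarging $C$,
$$\widetilde T=R\wedge\prod_{l\notin C}(1+h_l\wedge p_l),\qquad (p_l)\in U_{[n]\setminus C}(A),\tag{5}$$
with $R$ supported on the modes in $C$.

**Step 3: choosing a mode.** There is $i\notin C$ with the following property. For every finite set $C'\supseteq C\cup\{i\}$, there are $I\ni i$ disjoint from $C$ and $J$ disjoint from $C'$ such that $J$ separates $I$. There are three cases.

- If some node carries infinitely many modes, take $i\notin C$ on that node. Put $I=\{i\}$, and let $J$ be one mode on the same node outside $C'$.
- If every simple factor carries finitely many modes, there are infinitely many factors. Let $I$ consist of the modes of a factor avoiding $C$, and let $J=\emptyset$.
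- Otherwise some classical diagram has infinitely many occupied nodes along an unbranched path. The nodes of $C$ cut their ordered list into finitely many stretches. Take $i$ in the middle of an infinite stretch. Let $J$ consist of one mode outside $C'$ on each side of $i$ in that stretch, and let $I$ contain the modes on the nodes strictly between them.

**Step 4: reconstruction.** Apply Step 1 to this $i$, obtaining new $z,S,\varepsilon,x_l$. Comparing (4) with (5), we find that $x_l$ has coefficients in $S$ and $\varepsilon(x_l)=p_l$ for all $l$ outside a finite set $C'\supseteq C\cup\{i\}$. Choose $I,J$ as in Step 3.

Lift $(p_l)_{l\in I\cup J}$ to an $S$-point $(x_l')$ of $U_{I\cup J}$ that agrees with $(x_l)$ on $J$. By gluing,
$$y_j=\pi_Iz_j\wedge\prod_{l\in I}(1+h_l\wedge x'_{l,j})$$
lies in $X(K)$. By Proposition 5.4(a) and (5),
$$\sum_jy_j=\Big(\pi_I\widetilde T\wedge\prod_{l\in I}(1+h_l\wedge p_l)\Big)(1)+O(t)=T+O(t).$$
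Hence $T\in\sigma_r(X)$.

### 6.3 Finitely Many Modes

Write the part of $\lambda$ on the distinguished factor as $\sum\lambda_a\epsilon_a$. Give a vector in $E$ of weight $\pm\epsilon_a$ the *level* $\pm\lambda_a$, and give a vector of weight zero the level $0$. There are finitely many levels. Let $q$ be the highest level whose space $E_q$ has infinite dimension. Then $\kappa=\dim E_{>q}$ is finite.

Let $\mathfrak n\subset\mathfrak g$ be the sum of the root spaces that pair negatively with $\lambda$. It lowers levels, and $\exp(\mathfrak n)v$ is the set of points of $X$ with constant term $1$.

We speak of the *central case* if $E$ carries a bilinear form and $q=0$. For a space $F$, let $H(F)$ denote its isometry group in the central case and $\mathrm{GL}(F)$ otherwise. In the latter case, $H(E_q)$ acts dually on $E_{-q}$ when there is a form.

The group $H(E_q)$ preserves $L$ and $L^*$ and normalizes $\mathfrak g$ and $\mathfrak n$. So its action on $\Lambda L$ by algebra automorphisms preserves $X$ and $Z_d(X)$. As a module,
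$$L=L_+\oplus L_-\oplus(\text{a trivial module}).$$
Here $L_+$ consists of the multiplications by $E_q$ in the exterior modes with $k\le\kappa$. The summand $L_-$ is a finite sum of copies of $E_q^*$. It is zero if all modes of the distinguished factor are exterior with $k\le\kappa$, which includes the central case.

In an exterior mode with $k\le\kappa$, the map $\beta\mapsto\iota_\beta T$ on $E^*$ has rank at most $rk$, because the relevant minors are equations of finite degree. Thus $T$ and $\widetilde T$ involve only a finite-dimensional part of $L_+$.

Call a splitting $E_q=E'\oplus E''$ *admissible* if:

- $\dim E''=2r\kappa+2$;
- the splitting is orthogonal in the central case;
- $H=H(E'')$ fixes pointwise both the support of $R$ and the part of $L_+$ involved in $T$.

Only finitely many vectors and covectors of $E_q$ have to be fixed. So $E''$ can be chosen inside any given subspace of finite codimension.

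Let $\pi$ be the equivariant projection of $L$ onto $L^H$, and put $T_0=\pi T$. By Lemma 5.2, $T_0$ has fiber algebra $A$ and $\widetilde T_0=\pi\widetilde T$.

**Lemma 6.2.** *For every admissible splitting, $T_0\in\sigma_r(X)$.*

*Proof.* If $L_-=0$, then $T_0=T$. Otherwise, grade $\Lambda L$ by the scalars in $\mathrm{GL}(E'')$. The vector $T$ involves no variable of weight $+1$, so $T_0$ is a limit of translates of $T$. In both cases $T_0\in Z_d(X)$.

Split $E''=F_1\oplus F_2$ with $\dim F_2=2$, orthogonally in the central case. Delete $F_2$ from $E$, along with its dual copy if there is one. This gives a subgroup $G_1$ of smaller rank and a cone $X_1=\mathbb C\,G_1v\subseteq X$ with the same number of modes. In the half-spin run, it is again a half-spin cone. Both $X_1$ and $T_0$ lie in $\Lambda L_1$, where $L_1$ omits the copies of $F_2$ and $F_2^*$.

Let $P$ be a polynomial of degree at most $d$ on $\Lambda L_1$ that vanishes on $\sigma_r(X_1)$. We show that $P(T_0)=0$. Since $H(F_1)$ is reductive, fixes $T_0$ and preserves $X_1$, we may assume that $P$ is invariant.

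By the first fundamental theorem [11], the invariant multilinear forms of a general linear, orthogonal or symplectic group are spanned by complete contractions. Reading the same contractions in $E''$ extends $P$ to an $H$-invariant polynomial $\widehat P$ on $\Lambda L$ of degree at most $d$.

Consider $x=\sum_{j=1}^rc_j\exp(\xi_j)v$ with $\xi_j\in\mathfrak n$. Such points are dense in $\sigma_r(X)$. The blocks $E_{>q}\to E''$ of the $\xi_j$ have images spanning at most $r\kappa$ dimensions. After translation by $H$, these images lie in $F_1$. In the central case this uses Witt's theorem, and the $\xi_j$ then lie in $\mathfrak g_1$.

In the other case, the $\xi_j$ then have no component of positive weight under scaling of $F_2$. Their limits under this scaling lie in $\mathfrak g_1$.

Thus the closure of $Hx$ meets $\sigma_r(X_1)$, and $\widehat P(x)=0$. So $\widehat P$ is an equation of $\sigma_r(X)$, and $P(T_0)=\widehat P(T_0)=0$. By minimality,
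$$T_0\in Z_d(X_1)=\sigma_r(X_1)\subseteq\sigma_r(X).\qquad∎$$

If $L_-=0$, this finishes the proof. Assume that $L_-\ne0$. Let $D$ be the finite-dimensional space of $G$-equivariant maps $\delta:E\to W$ with $\delta(E_q)\subseteq L^*$.

**Lemma 6.3.** *There is a linear map $f:E_q\to E\otimes A$, with $f(a)-a\in E_{<q}\otimes A$, such that*
$$\delta(f(a))\,\widetilde T=0\qquad\text{for all }\delta\in D\tag{6}$$
*holds for all $a$ in a subspace of finite codimension.*

*Proof.* Either there is an exterior mode with $k=\dim E_{\ge q}$, or there is a spin mode and $E_{\ge q}\oplus E_{\le-q}$ has codimension at most two in $E$. Let $\delta_0\in D$ be exterior or Clifford multiplication in that mode. It is injective, and it maps a subspace of codimension at most two in $E_{<q}$ into $L$. Choose a linear map $\rho:W\to E_{<q}$ such that $\rho\delta_0$ is the identity on $E_{<q}$.

For a two-form $\eta$ with arbitrary coefficients, put
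$$f_\eta(a)=a-\rho(\iota_{\delta_0a}\eta).$$
For $\delta\in D$, write $\delta(f_\eta(a))=\ell+\alpha$ according to $W=L\oplus L^*$, and define $\Psi_\eta^\delta(a)=\ell+\iota_\alpha\eta$. By (1),
$$\delta(f_\eta(a))\,e^\eta=\Psi^\delta_\eta(a)\wedge e^\eta.$$
The map $\Psi_\eta^\delta$ is a finite sum of compositions of fixed linear maps with at most two copies of $\eta$. Changing $\eta$ by finite rank therefore changes $\Psi_\eta^\delta$ by finite rank.

Suppose that $e^\eta=uv$ with $u\in\exp(\mathfrak n)$. Then $\delta(ua)$ kills $e^\eta$ for every $\delta\in D$ and $a\in E_q$. If $\delta_0(ua-a)\in L$, equation (1) gives $\delta_0(ua-a)=-\iota_{\delta_0a}\eta$, and hence $f_\eta(a)=ua$. So $\Psi_\eta^\delta$ has rank at most two.

Choose any admissible splitting. By Lemma 6.2, $T_0$ has a border decomposition $c_je^{\omega_j}\in X(K)$. Apply Proposition 5.4 to it. Each $\Psi^\delta_{\omega_j}$ has rank at most two. By (c), each $\Psi^\delta_{\eta_j}$ has finite rank, and so do the coefficients of $\Psi^\delta_\eta$ in a basis of $S$. Applying $\varepsilon$ and using (b), we find that $\Psi_\omega^\delta$ has finite rank.

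Take $f=f_\omega$. Require that $\Psi^\delta_\omega(a)=0$, and that the $L^*$-part of $\delta(f(a))$ vanish on the support of $R$, for all $\delta\in D$. These conditions have finite codimension, and by (3) they imply (6). ∎

*Completion of the proof of Theorem 3.2.* Choose a new admissible splitting such that (6) holds on $E''$. Grade by the scalars in $\mathrm{GL}(E'')$.

Suppose $E$ carries a form. There are $\delta,\delta'\in D$ such that the anticommutator of $\delta(a)$ and $\delta'(b)$ is a nonzero multiple of $(a,b)$. One takes multiplication and contraction in an exterior mode, or Clifford multiplication twice in a spin mode. By (6), $(f(a),f(b))\widetilde T=0$ for $a,b\in E''$. Hence $f(E'')$ is isotropic over $A$.

Consider the unipotent subgroup of $G$ given by the negative weights. It acts simply transitively on the scheme of graphs over $E''$, or of isotropic graphs if there is a form. So there is $\xi\in\mathfrak g\otimes A$, with only negative weights, such that $g=\exp\xi$ satisfies $ga=f(a)$ on $E''$.

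By (6), the operators $\delta(a)$ with $\delta\in D$ and $a\in E''$ kill $g^{-1}\widetilde T$. They span the contractions dual to the variables of weight $-1$. Thus $g^{-1}\widetilde T$ has no component of negative weight. On the other hand, $\widetilde T$ is $\widetilde T_0$ plus terms of negative weight, and the same is therefore true of $g^{-1}\widetilde T$. It follows that
$$\widetilde T=g\,\widetilde T_0.$$

By Lemma 6.2, $T_0$ has a border decomposition $(z_j)$ in $X$ with at most $r$ terms. Take $S$ and $\varepsilon$ from Proposition 5.4. Lift $\xi$ to $\widehat\xi\in\mathfrak g\otimes S$ with only negative weights. Each $\exp(\widehat\xi_j)z_j$ lies in $X(K)$, and (a) gives
$$\sum_j\exp(\widehat\xi_j)z_j=(g\,\widetilde T_0)(1)+O(t)=T+O(t).$$
Hence $T\in\sigma_r(X)$. This contradiction completes both runs. ∎

## 7 Conclusions and Future Prospects

A vector of bounded border rank consists of a bounded core and factors defined over its fiber algebra. Every border decomposition of a suitable restriction carries that algebra, so the factors can be restored without adding terms. This answers Question 1 for all rational homogeneous varieties.

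Three questions remain. First, the ultraproduct argument gives no numerical value for $d(r)$. The explicit bound in Theorem 3.1 suggests that one could be extracted. Second, our theorem concerns zero sets, and we do not prove that the ideals of all these varieties are generated in uniformly bounded degree. Third, Lemmas 5.1, 6.1 and 6.2 use characteristic zero, so positive characteristic would require other arguments.
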